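# Which Orderings Determine Capacity? A Dichotomy for the K-User Broadcast Channel with Two Nested Multicast Messages

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $K$-user discrete memoryless (DM) broadcast channel (BC) with two nested multicast messages, all receivers decode a common message and $L$ of them also decode a private one. The known capacity results assume less noisy or more capable relations between receivers. We determine exactly which sets of relations between private and common receivers suffice, for all $K$ and $L$.

Besides the trivial case with no common receiver, only two families suffice. Both were solved by Salman and Varanasi. In one, a single private receiver is less noisy than all but at most one of the common receivers. In the other, a single common receiver is more noisy than all the private receivers. For every other set of relations, no algorithm approximates the capacity region to within any fixed number of bits. This holds even if every private receiver is also more capable than every common receiver. In particular, the region is uncomputable for four receivers when each of two private receivers is less noisy than each of two common receivers.

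## I. Introduction

A transmitter sends a common message $M_0$ to $K$ receivers and a private message $M_1$ to $L$ of them. These $L$ are the *private* receivers and the rest are the *common* receivers. Capacity results for this problem are stated in terms of two orderings of Körner and Marton [3].

**Definition 1.** $Y$ is *less noisy* than $Z$, written $Y\succ Z$, if $I(U;Y)\ge I(U;Z)$ for all $p(u,x)$.

**Definition 2.** $Y$ is *more capable* than $Z$, written $Y\succeq Z$, if $I(X;Y)\ge I(X;Z)$ for all $p(x)$.

Two receivers require no ordering [2]. Diggavi and Tse [4] treated one private or one common receiver under degradedness. Nair and El Gamal [5] solved two three-receiver classes under less noisy conditions. Salman and Varanasi [1] extended these results to general $K$ and $L$. They asked whether fewer relations suffice, already for $K=4$ and $L=1$ [1, Sec. III-D]. The unordered three-receiver case is listed as open in [6, Ch. 8].

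Later work showed that particular schemes fail. Superposition coding is suboptimal for $K=3$, $L=2$ [7], and Marton's bound is suboptimal for two private messages [8]. Salek and Smith [9] characterized the latter region using auxiliaries of unbounded cardinality. None of this excludes a better computable formula for nested messages.

Uncomputability is known for other networks. Wydaeghe [10] proved it for Gaussian relay and interference networks by encoding the projections of the theorem MIP\*=RE [11] in signal subspaces. He also reports results of Peng for discrete relay and interference channels. Those models have several transmitters. Here one transmitter controls all inputs, and prescribed orderings must hold for every input distribution.

### A. An Overview of Results

Theorem 1 shows that the list of classes in [1] cannot be extended by dropping or rearranging relations between private and common receivers. The proof identifies three small *cores*, at least one of which occurs in every unsolved pattern. Theorem 2 shows that each core is uncomputable.

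The first core is handled with Gaussian codes on complementary subspaces, an idea that also underlies [10]. Its converse combines Ozarow's device [14] with a lemma showing that weak Gaussian observations act linearly at a suitable scale.

In the other two cores the less noisy relations leave no room for this argument. There we use the fact that a less noisy relation is only a convexity condition. It does not fix the sign of higher-order interactions between two channel uses. We encode permutations in these interactions and apply the theorem of Bowen, Chapman and Vidick [12].

Section II fixes definitions, Section III states the results, and Section IV concludes. The detailed proofs are in Appendices A–E.

## II. Preliminaries and Definitions

Logarithms are natural. Let $\mathcal S$ and $\mathcal C$ be the sets of private and common receivers, with $|\mathcal S|=L\ge1$. The capacity region, under average error, is the closure of the set of pairs $(R_0,R_1)$ satisfying
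$$nR_0\le I(U;Y_c^n),\qquad nR_1\le I(X^n;Y_s^n|U),\qquad n(R_0+R_1)\le I(X^n;Y_s^n)\tag{1}$$
for all $s\in\mathcal S$ and $c\in\mathcal C$, for some $n$ and $p(u,x^n)$. Superposition coding over blocks gives achievability. Fano's inequality with $U=M_0$ gives the converse.

Both orderings pass to product channels, as one sees by changing one letter at a time. Also, $Y\succ Z$ if and only if $I(X;Y)-I(X;Z)$ is concave in $p(x)$ [18].

By (1), the following receivers can be deleted without changing the region:

- a private receiver more capable than another private receiver;
- a common receiver more capable than a private receiver (promote it to private first);
- a common receiver less noisy than another common receiver.

We therefore study relations that go from a private receiver to a common one.

**Definition 3.** A *pattern* is a set $E\subseteq\mathcal S\times\mathcal C$. We say that $s$ and $c$ are *joined* if $(s,c)\in E$. The class $\mathcal W(E)$ consists of the DM BCs with rational transition probabilities in which $Y_s\succ Y_c$ for all joined pairs. Its subclass $\mathcal W^*(E)$ also requires $Y_s\succeq Y_c$ for all $s\in\mathcal S$, $c\in\mathcal C$.

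The capacity region is *computable* on a class if an algorithm, given a channel in the class and a rational $\eta>0$, finds the region to within Hausdorff distance $\eta$.

We use two published theorems on two-player games. A tuple $(x,a,y,b)$ is *losing* if the questions $x,y$ have positive probability and the answers $a,b$ are rejected.

**Theorem A** ([11]; see [10, Sec. 4] for this form). From a Turing machine one can compute a finite game with the following properties. If the machine halts, there are real projective measurements $(P_{xa})_a$ of a common finite dimension, one for each question of each player, with $\operatorname{tr}(P_{xa}P_{yb})=0$ on all losing tuples. Otherwise every finite-dimensional entangled strategy wins with probability at most $1/2$.

**Theorem B** ([12]). From a Turing machine one can compute a finite synchronous game whose answers are bit strings. Consider strategies that answer with probabilities $\operatorname{tr}(P_{xa}P_{yb})/n$, for projective measurements in dimension $n$. If the machine halts, some such strategy always wins, and the $\pm1$ observables of its answer bits are signed permutation matrices. Otherwise every such strategy wins with probability at most $1/2$.

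## III. Main Results

### A. The Dichotomy

**Theorem 1.** The capacity region is computable on $\mathcal W(E)$, by a single-letter formula, in the following cases:

1. There is no common receiver.
2. There is one private receiver, and it is joined to all but at most one of the common receivers.
3. There is one common receiver, and it is joined to all private receivers.

For every other pattern, no algorithm approximates the capacity region on $\mathcal W^*(E)$ to within any fixed additive constant.

**Example 1.** Let $K=4$ and $L=1$. The relations $Y_1\succ Y_3$ and $Y_1\succ Y_4$ determine capacity [1]. The relation $Y_1\succ Y_4$ alone does not give a computable region, which answers the question of [1, Sec. III-D].

**Example 2.** Let $K=3$. The two classes of [5] are exactly the computable patterns. For $L=2$, weakening $Y_2\succ Y_3$ to $Y_2\succeq Y_3$ destroys computability, even if $Y_1\succ Y_3$ is kept.

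**Example 3.** If $L\ge2$ and $K-L\ge2$, no pattern gives a computable region, not even the complete one.

**Corollary 1.** Outside Cases 1–3, no formula with finitely many letters and computably bounded auxiliary alphabets gives the capacity region. Moreover, no effectively enumerable family of computable outer bounds is tight on the whole class.

*Proof.* Such a formula could be evaluated. Such a family, together with the inner bounds (1), would approximate the region from both sides. ∎

### B. Three Cores

The cores are the following systems.

| Core | Private | Common | Relations |
|---|---|---|---|
| I | $Y_1$ | $Y_2,Y_3$ | none |
| II | $Y_1,Y_2$ | $Y_3$ | $Y_1\succ Y_3$ |
| III | $Y_1,Y_2$ | $Y_3,Y_4$ | $Y_s\succ Y_c$ for all $s,c$ |

An *instance* of a core consists of a rational channel obeying its relations, a rational cost $c(x)$, and a rational weight $\beta$. We require $\lambda=\beta\times(\text{number of common receivers})$ to exceed $1$. Put
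$$\Phi=\operatorname*{avg}_s I(X^n;Y_s^n)-\beta\sum_c I(X^n;Y_c^n)+\sum_t\mathbb E\,c(X_t),\qquad \Theta=\sup_{n,\;p(x^n)}\frac{\Phi}{n}.\tag{2}$$

A pattern *contains* a core if some of its receivers can be identified with those of the core so that every joined pair among them is a relation of the core.

**Proposition 1.** If $E$ contains a core and the capacity region is computable on $\mathcal W^*(E)$, then $\Theta$ is computable on the instances of that core.

The proof is in Appendix A.

**Theorem 2.** For each of the three cores, $\Theta$ is not computable.

*Proof.* Appendices B, D and E treat the three cores in the same way. Each starts from an uncomputable quantity that is a supremum of uniformly computable numbers. It then builds a family of instances with two properties.

- After an explicit rescaling and the addition of a computable error term, $\Theta$ is an upper bound on the quantity.
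- These upper bounds converge to the quantity.

If $\Theta$ were computable, the quantity could be approximated from both sides. The convergence need not be effective. ∎

*Proof of Theorem 1.* Case 1 is a compound channel. Case 2 is [1, Theorem 3], and Case 3 is [1, Theorem 1(ii)]. The support lemma bounds their auxiliary alphabets.

Consider any other pattern. If $L=1$, two common receivers are not joined to the private one, so $E$ contains Core I. If $L\ge2$ and some pair is not joined, take that pair as $(Y_2,Y_3)$ in Core II. If $L\ge2$ and all pairs are joined, there are at least two common receivers, so $E$ contains Core III. By Proposition 1 and Theorem 2, the region is not computable on $\mathcal W^*(E)$.

Finally, the $m$-th power of a channel stays in the class, and its region is $m$ times the original one. An algorithm with fixed additive error would therefore give arbitrary accuracy. ∎

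### C. Scope of the Classification: A Discussion

The classification concerns the receivers that remain after redundant ones are deleted. A deleted receiver can carry extra information, because an intermediate channel can make a converse work [19]. We do not classify such situations. We also do not treat more capable relations between two common receivers, which [1] does not use.

The alphabets of the hard channels are finite but not uniformly bounded. Cores II and III exploit the gap between less noisy and degraded channels, so they make no claim about degraded ones.

## IV. Conclusion

For two nested multicast messages, pairwise relations between private and common receivers give a computable capacity region exactly in the cases already covered by [1]. Further general capacity theorems must use other structure, such as degradedness, intermediate channels or restricted alphabets.

## Appendix A: Proof of Proposition 1

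Notation is local to each appendix, except that Appendices D and E use Appendix C.

Fix an instance and $\eta>0$, and let $h=\log|\mathcal X|$. Call the receivers of the core *active*. Let $Q$ range over a finite set of positive rational laws such that every $P$ has $D(P\|Q)\le\eta$ for some $Q$ in the set. For each active receiver $j$, let $d_j$ range over an $\eta$-grid in $[0,h]$. Put
$$\ell(x)=\beta\sum_cD\big(W_c(\cdot|x)\,\|\,QW_c\big),\qquad r_s(x)=b+c(x)-\ell(x)-d_s,$$
where the constant $b$ makes every $r_s$ positive.

Enlarge the input to $\tilde X=(X,\theta,(\phi_s)_s)$. Each new symbol has an alphabet of log-size $M$, with $M$ large. Below, a symbol that is not seen is erased, and probabilities are rounded up to nearby rationals.

- Active private receiver $s$ sees $Y_s$ and $\theta$. It sees $\phi_s$ with probability $r_s(X)/M$.
- Active common receiver $c$ sees $Y_c$. It sees $\theta$ with probability $p_c=1/\lambda+d_c/M$.
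- Every other common receiver sees $\theta$ with probability $(1+1/\lambda)/2$.
- Every other private receiver sees the whole input.

All relations in $E$ hold. Let $B=M+b+\beta\sum_cd_c-\operatorname{avg}_sd_s$.

*Upper bound.* Let $U'=(U,\theta^n)$. For large $M$,
$$I(\tilde X^n;\tilde Y_s^n|U)\le H(\theta^n|U)+I(X^n;Y_s^n|U')+\sum_t\mathbb E\,r_s(X_t)+n\eta,$$
$$I(U;\tilde Y_c^n)\le p_c\big(nM-H(\theta^n|U)\big)+I(X^n;Y_c^n)-I(X^n;Y_c^n|U').$$
The first line bounds the entropy of the erased $\phi_s^n$. The second uses Shearer's inequality. We have $\beta\sum_cp_c\ge1$ and $\beta\sum_cI(X^n;Y_c^n)\le\sum_t\mathbb E\,\ell(X_t)$. The first two constraints of (1) therefore give $R_1+\lambda R_0\le B+\Theta+O(\eta)$.

*Lower bound.* Take any $p(x^n)$. Let $P$ be its average marginal and let $I_j=I(X^n;Y_j^n)/n$. Concatenate many independent copies and permute all positions uniformly at random. Let $U$ consist of this permutation and a uniform $\theta$-sequence, and let the $\phi_s$ be uniform.

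Each output sequence $Y_c$ is exchangeable and its type concentrates. Its information rate about the input thus tends to $I(P,W_c)$. Choose $Q$ for $P$, and choose $d_s\approx I_s$ and $d_c\approx h-I(P,W_c)+I_c$. Up to $O(\eta)$, (1) then allows
$$R_0=M/\lambda+h,\qquad R_1=b+\mathbb E_P(c-\ell).$$
For large $M$, the sum-rate constraints and the inactive receivers are slack, since the information in $\theta$ alone exceeds $R_0$ at the receivers concerned. For this pair $R_1+\lambda R_0\ge B+\Phi/n-O(\eta)$.

*More capable relations.* Identify the alphabet of $\tilde X$ with $\mathbb Z_g$. Replace the input by $q$ shares $Z_1,\dots,Z_q$ with sum $\tilde X$. Give the private receivers $T=(i,(Z_j)_{j\ne i})$, where $i$ is uniform. Erase each common output with probability $1/q$.

Han's inequality gives $I(Z;T)\ge(1-1/q)H(\tilde X)$, so the new channel is in $\mathcal W^*(E)$. Adding $T^n$ to $U'$ raises the upper bound by at most $(q-1)\log g$. Uniform shares raise the achieved $R_1$ by the same amount, and the erasures cost $O(q^{-1}\log g)$.

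Take $q$ large. Then the maximum, over the finitely many choices of $Q$ and $(d_j)$, of $\max(R_1+\lambda R_0)-B-(q-1)\log g$ is within $O(\eta)$ of $\Theta$. ∎

## Appendix B: Core I

Let $R=\operatorname{diag}(1,\dots,k)/k$, and let $M$ be a symmetric $k\times k$ matrix. Both act on $\mathbb R^k\otimes\mathbb R^n$. For matrices, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the Frobenius product and norm. For random vectors, $\langle X,Y\rangle=\mathbb EX^{\mathsf T}Y$, $\|X\|^2=\langle X,X\rangle$ and $\|X\|_R^2=\langle X,RX\rangle$. Constants in $\lesssim$ do not depend on $n$, on the input law, or on the small parameters.

### 1. A matrix problem

Let $Q(C)=\operatorname{tr}(RCRC)$ and
$$v(M)=\sup_n\frac1n\max_{0\preceq C\preceq I}\big(Q(C)+\langle M,C\rangle\big).$$
By convexity, the maximum is attained at a projection.

**Lemma 1.** The function $v$ is not computable.

*Proof.* Following the projective packings of [13], associate with the game of Theorem A the quantity
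$$\mathcal E=\sum_x\Big\|I-\sum_aP_{xa}\Big\|^2+\sum_{\text{losing}}\operatorname{tr}(P_{xa}P_{yb}),$$
where the $P_{xa}$ are arbitrary real $n\times n$ projections. If the machine halts, then $\inf\mathcal E/n=0$.

Conversely, suppose $\mathcal E/n\to0$. Conjugate each $P_{xa}$ by $\max(I,\sum_aP_{xa})^{-1/2}$ and add the remainder to one outcome. This gives measurements within $o(\sqrt n)$ of the originals. On a maximally entangled state they win with probability tending to one. So $\inf\mathcal E/n>0$ exactly when the machine does not halt, and the infimum is not computable.

Use $2\operatorname{tr}(P_iP_j)=\operatorname{tr}P_i+\operatorname{tr}P_j-\|P_i-P_j\|^2$. Up to a constant multiple of $n$, $-\mathcal E$ is the value at $P=\bigoplus_iP_i$ of
$$f(P)=\tfrac12\|[N,P]\|^2+\langle\Lambda,P\rangle,$$
for a computable antisymmetric $N$ and diagonal $\Lambda$. Let $\omega$ be the supremum of $f(P)/n$ over block-diagonal $0\preceq P\preceq I$. By convexity, projections suffice.

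Take $M=-R^2+\tau[R,N]+\tau^2\Lambda$. For a projection $P$ put $Y=[R,P]$ and $N_P=PN(I-P)+(I-P)NP$. Then
$$Q(P)+\langle M,P\rangle=-\tfrac12\|Y\|^2+\tau\langle N_P,Y\rangle+\tau^2\langle\Lambda,P\rangle\le\tau^2f(P).$$
A maximizer has nonnegative value, so $\|Y\|\lesssim\tau\sqrt n$. It is thus within $O(\tau\sqrt n)$ of its block-diagonal part. Hence $v\le\tau^2\omega+O(\tau^3)$.

Conversely, let $P$ be a block-diagonal projection. Solve $[R,X]=\tau N_P$ with zero diagonal blocks. Then $X$ is symmetric and off-diagonal with respect to $P$. Conjugating $P$ by $\exp[X,P]$ gives a projection $P+X+O(\tau^2)$, in operator norm. Its value is $\tau^2f(P)+O(\tau^3n)$.

So $v=\tau^2\omega+O(\tau^3)$ with a computable constant. Since $v$ is Lipschitz in $M$, rational $M$ suffice. ∎

### 2. Two estimation lemmas

Let $\gamma$ be the standard Gaussian law. For $\Gamma\succeq0$, the *observation* of $X$ with kernel $\Gamma$ is $Z_\Gamma=\Gamma X+\xi_\Gamma$, where $\xi_\Gamma\sim N(0,\Gamma)$ is independent of $X$. For independent observations, the sum is a sufficient statistic and the kernels add.

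We use two standard facts [15]. The gradient of $I(X;Z_\Gamma|U)$ in $\Gamma$ is $\frac12\mathbb E\operatorname{Cov}(X|U,Z_\Gamma)$. The Jacobian of the posterior mean in $Z_\Gamma$ is the posterior covariance.

**Lemma 2.** Let $G=A+B$ and $\iota=I(A;B)+W_2^2(G,\gamma)$. For every random variable $V$,
$$\big\|\mathbb E[A|B]+\mathbb E[B|A]\big\|^2\lesssim\iota,\qquad \big\|\mathbb E[B|A,V]-\mathbb E[B|A]\big\|^2\lesssim I(B;V|A)+\iota.$$

*Proof.* A signed sum of at most three standard Gaussian vectors, however dependent, is subgaussian with an absolute constant. Let $H$ be such a sum of vectors distributed as $G$. Couple each summand to a Gaussian vector and apply the Donsker–Varadhan inequality. This gives $\|\mathbb E[H|V']\|^2\lesssim I(H;V')+W_2^2(G,\gamma)$ for every $V'$.

We now resample, as in entropic sumset theory [17]. Draw $A'$ from its conditional law given $B$, and $B'$ from its conditional law given $A$, independently of everything else.

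For the first bound take $H=A'+B'=(A'+B)+(A+B')-(A+B)$ and $V'=(A,B)$. Here $I(H;V')\le2I(A;B)$.

For the second take $H=B-B'=(A+B)-(A+B')$ and $V'=(A,V)$. Here $I(H;V')\le2I(A;B)+I(B;V|A)$. ∎

**Lemma 3.** Let $\Sigma=\mathbb E\operatorname{Cov}(X|U)$ satisfy $\operatorname{tr}\Sigma\lesssim n$. Suppose that, for every $V$,
$$\|\mathbb E[X|U,V]-\mathbb E[X|U]\|^2\lesssim I(X;V|U)+s^2n.$$
Put $m_\Gamma=\mathbb E[X|U,Z_\Gamma]-\mathbb E[X|U]$. Then there is $\sigma\in[s,\sqrt s]$ such that $C=\mathbb E[\operatorname{Cov}(X|U,Z_{\sigma I})\,|\,U,X]$ satisfies, uniformly as $s\to0$,
$$\|m_{sR}\|_R^2\le s\,\mathbb EQ(C)+o(sn),\qquad \mathbb E\|C\|^2\lesssim n,\qquad\operatorname{tr}(\Sigma-\mathbb EC)\lesssim\sigma n.$$

*Proof.* Let $\Gamma$ be $I$ or $R$, let $\sigma\ge s$, and put $g(\sigma)=\|m_{\sigma\Gamma}\|_\Gamma^2$. The hypothesis gives $\|m_{\sigma\Gamma}\|^2\lesssim\sigma n$.

Take two independent observations $Z^1,Z^2$ with kernel $\sigma\Gamma$. Let $m^1,m^2$ be their estimates and $m^{12}$ the joint estimate. The gradient formula gives $I(Z^1;Z^2|U)\le\frac12\int_0^{2\sigma}g\lesssim\sigma^2n$.

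Apply the hypothesis to a posterior sample of $X$ given $(U,Z^1)$, with $V=Z^2$. This gives $\|\mathbb E[m^1|U,Z^2]\|^2\lesssim\sigma^2n$, and so
$$|\langle m^1,\Gamma m^2\rangle|\lesssim\sigma^{3/2}n.\tag{3}$$
Consequently
$$\|m^{12}-m^1-m^2\|_\Gamma^2=g(2\sigma)-2g(\sigma)+O(\sigma^{3/2}n).\tag{4}$$
Thus $g(\sigma)/\sigma$ is $O(n)$, and it increases under doubling up to summable errors $O(\sqrt\sigma\,n)$.

Take $\Gamma=I$. Among the doublings from $s$ to $\sqrt s$, there is one for which (4) is $o(\sigma n)$. Let $\sigma$ now be its upper endpoint.

Given $(U,X)$, expand $m_{\sigma I}$ in Hermite polynomials of the noise. The degree-$j$ part of a function of $\xi^1+\xi^2$ has only a fraction $2^{1-j}$ of its squared norm in the space of sums $f_1(\xi^1)+f_2(\xi^2)$. The parts of degree at least two therefore have squared norm $o(\sigma n)$. So does the constant part, by (3). By Gaussian integration by parts, the linear part is $C\xi_{\sigma I}$. Hence
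$$\|m_{\sigma I}-C\xi_{\sigma I}\|^2=o(\sigma n),$$
and in particular $\mathbb E\|C\|^2\lesssim n$.

Split $Z_{\sigma I}=Z_{\sigma R}+Z_{\sigma(I-R)}$ and condition on $(U,Z_{\sigma R})$. Jensen's inequality gives
$$\|m_{\sigma R}\|_R^2\le\|C\xi_{\sigma R}\|_R^2+o(\sigma n)=\sigma\,\mathbb EQ(C)+o(\sigma n).$$
Equation (4) with $\Gamma=R$ transfers this bound down to $s$. Finally, $\Sigma-\mathbb EC$ is the covariance of $m_{\sigma I}$. ∎

### 3. The instance

Let $\beta=3/4$ and $\nu=s^4$. The input is a pair $(a,b)$ of points of a finite grid in $\mathbb R^k$. The grid quantizes every $N(0,\Sigma)$ with $\Sigma\preceq I$ to mean square error $s^{12}$. The outputs are as follows.

- $Y_1=a+b+N(0,\nu I)$.
- $Y_2$ is $a$, together with an observation of $b$ with kernel $s(I+R)$.
- $Y_3$ is $b$, together with an observation of $a$ with kernel $s(I-R)$.

Put $M'=M-2R+R^2$ and $\kappa=\operatorname{tr}(R-R^2/2)-k/2$. The cost is
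$$c=\tfrac34c_1-\tfrac18\big(k\log(1+1/\nu)+|a+b|^2-k\big),$$
$$c_1=\tfrac s2\big(|a+b|^2+b^{\mathsf T}Rb-a^{\mathsf T}Ra\big)+s^{7/4}a^{\mathsf T}b+\tfrac{s^2}2\big(b^{\mathsf T}M'b+\kappa\big).$$

We prove that
$$\tfrac38s^2\big(v(M)-O(s)\big)\le\Theta\le\tfrac38s^2\big(v(M)+o(1)\big),\tag{5}$$
with a computable constant on the left.

The outputs can afterwards be made finite and rational. Replacing a channel $W$ by $W'$ changes $I(X^n;Y^n)/n$ by at most $\sup_P|I(P,W)-I(P,W')|$, as one sees by changing one letter at a time. This supremum is computable, and it tends to zero under fine quantization. So (5) and Lemma 1 prove Theorem 2 for Core I.

*Lower bound.* Given a projection $P$, take a standard Gaussian vector $G$ and quantize $(I-P)G$ and $PG$ to get $A$ and $B$. These are independent. Convexity of divergence gives $I(A,B;Y_1)\ge\frac{nk}2\log(1+1/\nu)-O(s^6n)$.

Use many copies of this block with independent random codebooks. Take their rates just below the multiple access corner point $(I(A;Y_1),\,I(B;Y_1|A))$. Then $Y_1$ decodes both codewords.

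Each common receiver obtains at most the rate of one codebook, plus the information in its weak observation. Averaged over codebooks, the latter is at most its value for the original block. This value is at most the Gaussian log-determinant bound. Expanding the logarithm to second order gives, per block,
$$\Phi\ge\tfrac38s^2\big(Q(P)+\langle M,P\rangle\big)-O(s^3n).$$

*Upper bound.* Use $I(X;Y_1)\le\frac14I(X;Y_1)+\frac34H(A,B)$. Absorb the noise of $Y_1$ into $B$, so that $G=A+B$ is the output $Y_1$. By data processing, this lowers the bound by at most $O(\nu n)$. From now on $Z_\Gamma$ observes $G$. We obtain $\Phi\le\frac34\Xi+O(\nu n)$, where
$$\Xi=-\tfrac13D(G\|\gamma)-I(A;B)-I(B;Z_{s(I+R)}|A)-I(A;Z_{s(I-R)}|B)+\mathbb E\sum_tc_1 .$$
Since $v\ge0$, we may assume $\Xi\ge0$.

*Step 1: a priori bounds.* Put $f=\mathbb E[A|B]$, $f'=\mathbb E[B|A]$ and $e=f+f'$. Put also
$$tn=D(G\|\gamma)+I(A;B),\qquad un=\|f\|^2+\|f'\|^2.$$
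Let $\Sigma_B=\mathbb E\operatorname{Cov}(B|A)$, and define
$$a_\Gamma=\mathbb E[B|A,Z_\Gamma]-f',\qquad \Delta_B(\Gamma)=\tfrac12\langle\Gamma,\Sigma_B\rangle-I(B;Z_\Gamma|A).$$
The derivative of $\Delta_B$ in direction $R$ is $\frac12\|a_\Gamma\|_R^2$. Define $b_\Gamma$ and $\Delta_A$ by exchanging $A$ and $B$. Let $\Delta_G(\Gamma)=\frac12\langle G,\Gamma G\rangle-I(G;Z_\Gamma)$.

Using $2\langle A,B\rangle=\langle e,G\rangle-un$, we find
$$\begin{aligned}\Xi={}&-\tfrac13D(G\|\gamma)-I(A;B)+\tfrac s2\langle e,G\rangle+\tfrac s2\langle f'-f,Re\rangle+\Delta_B(s(I+R))+\Delta_A(s(I-R))\\&+\tfrac12s^{7/4}\big(\langle e,G\rangle-un\big)+\tfrac{s^2}2\big(\langle B,M'B\rangle+n\kappa\big).\end{aligned}\tag{6}$$
Talagrand's inequality [16] and Lemma 2 give $\|G\|^2\lesssim(1+t)n$ and $\|e\|^2\lesssim tn$. They also bound both $\Delta$ terms by $O(s^2+st)\,n$. Hence
$$0\le\Xi/n\le-t/3-s^{7/4}u/2+O\big(s\sqrt t+st+s\sqrt{tu}+s^2(1+u)\big).$$
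It follows that $t\lesssim s^2$ and $u\lesssim s^{1/4}$.

*Step 2: conditioning.* Let $\Gamma\preceq2\sigma I$ with $s\le\sigma\le\sqrt s$, and let $Z=Z_\Gamma$. Under $\gamma$, the posterior is $N((I+\Gamma)^{-1}Z,(I+\Gamma)^{-1})$. The chain rule for divergence and Talagrand's inequality therefore give
$$\mathbb E\,W_2^2\big(\text{law}(G-Z\,|\,Z),\gamma\big)\lesssim\sigma^2n.$$
In particular $\|\mathbb E[G|Z]-Z\|^2\lesssim\sigma^2n$. So $\Delta_G(\Gamma)\lesssim\sigma^2n$ and $\Delta_G(sI)=s^2nk/4+o(s^2n)$.

The chain rule also gives
$$0\le I(A;B|Z)=I(A;B)-\tfrac12\langle e,\Gamma G\rangle+\Delta_G(\Gamma)-\Delta_A(\Gamma)-\Delta_B(\Gamma)\lesssim\sigma^2n.\tag{7}$$
Thus Lemma 2 applies conditionally on $Z$ to the pair $(A-Z,B)$, with average $\iota\lesssim\sigma^2n$. Subtracting the unconditional version of its first bound yields
$$\|a_\Gamma+b_\Gamma-\xi_\Gamma\|^2\lesssim\sigma^2n.\tag{8}$$

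*Step 3: a second difference.* Insert the left inequality of (7), with $\Gamma=sI$, into (6). This is Ozarow's device [14]. With $\Gamma_r=s(I-R)+rR$ we get
$$\Xi\le\frac{s^2nk}4+\frac12\int_0^s\big(\|a_{\Gamma_r+sR}\|_R^2-\|b_{\Gamma_r}\|_R^2\big)\,dr+\frac{s^2}2\big(\langle M',\Sigma_B\rangle+n\kappa\big)+o(s^2n).$$
By (8) and Gaussian integration by parts,
$$\|b_{\Gamma_r}\|_R^2=\|a_{\Gamma_r}\|_R^2+\operatorname{tr}(R\Gamma_r)-2\langle R\Gamma_r,\Sigma_B\rangle+o(sn).$$
Since $\int_0^s\Gamma_r\,dr=s^2(I-R/2)$, the definitions of $M'$ and $\kappa$ leave
$$\Xi\le\frac12\int_0^s\Big(\|a_{\Gamma_r+sR}-a_{\Gamma_r}\|_R^2+s\langle M,\Sigma_B\rangle\Big)dr+o(s^2n).$$

*Step 4: the matrix problem.* Apply Lemma 3 with $X=B$ and $U=(A,Z_{\Gamma_r})$. Its hypothesis is the conditional form of the second bound in Lemma 2. The integrand above is then at most $s\,\mathbb E(Q(C)+\langle M,C\rangle)+o(sn)$.

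Let $C'\succeq0$ be defined like $C$, at the same $\sigma$, with $A$ and $B$ exchanged. Take (8) with $\Gamma=\Gamma_r+\sigma I$, and extract the part linear in $\xi_{\sigma I}$. This gives $\mathbb E\|C+C'-I\|^2\lesssim\sigma n$.

Since $C-I\preceq C+C'-I$, the matrix $C$ is within $o(\sqrt n)$ of $\min(C,I)$ in mean square. The integrand is therefore at most $sn(v(M)+o(1))$, which proves (5). ∎

## Appendix C: Tools for Cores II and III

### 1. Triangle systems

A *triangle system* consists of finitely many triangles $\tau$ and a list of pairs of arrows with positive rational weights. An *arrow* is a triple $(\tau,i,j)$ with distinct $i,j\in\{1,2,3\}$. The two arrows of a pair lie in different triangles, and any two triangles share at most one pair.

A *solution* gives each $\tau$ three permutations $g_{\tau,1},g_{\tau,2},g_{\tau,3}$ of $[n]$ that differ pairwise at every point. The arrow $(\tau,i,j)$ then denotes $g_{\tau,j}g_{\tau,i}^{-1}$. The *overlap* of two permutations is the fraction of points at which they agree. The *value* of the solution is the weighted sum of the overlaps of the listed pairs. Let $\omega$ be the supremum of all values.

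A partial solution that misses a fraction $\eta$ of the points has value at most $\omega+O(\eta)$. To complete it, take three copies of $[n]$ and place the three members of each missing triple in different copies.

**Lemma 4.** The quantity $\omega$ is not computable.

*Proof.* For a word $w$ in permutations, let $\operatorname{fix}(w)$ be its fraction of fixed points. We first show that $\sup\sum_wc_w\operatorname{fix}(w)$ is not computable, for finite rational sums.

A signed permutation is a permutation commuting with a fixed-point-free involution $J$. Its normalized trace is $\operatorname{fix}(w)-\operatorname{fix}(Jw)$. So the winning probability in Theorem B is such a sum.

Add penalty terms requiring that $J$ be fixed-point-free, that all generators be involutions commuting with $J$, and that observables of the same question commute. A violation on a fraction $\eta$ of the points is repaired by changing a fraction $O(\eta)$. Indeed, first repair $J$, doubling the set if needed. Then, for each question, keep the intact orbits and let its observables act trivially elsewhere. With a computable penalty weight, the supremum is at least $1$ if the machine halts and at most $1/2$ otherwise.

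Now take a finite prefix-closed set of words containing the relevant words, the generators and their inverses. Introduce symbols $A_w,B_w$ for fixed-point-free permutations. Impose $A_uA_v=B_{uv}$ whenever $u$, $v$ and $uv$ are in the set.

These equations say that $A_1$ commutes with every $A_w$ and that $\sigma_w=A_1^{-1}A_w$ is multiplicative. The overlap of $A_w$ with $A_1$ is $\operatorname{fix}(\sigma_w)$. If $c_w<0$, add symbols $D_w,E_w$ with $A_wD_w=E_w$. The overlap of $E_w$ with $A_1$ is then at most $1-\operatorname{fix}(\sigma_w)$. Reward the first overlap if $c_w>0$ and the second if $c_w<0$, with weight $|c_w|$.

Make each symbol an arrow of its own triangle, and make each equation a triangle. Tie each occurrence of a symbol to that arrow by heavily weighted pairs, routed through a fresh triangle. Violated ties change the objective at most linearly, so a computable weight suffices.

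It remains to realize given $\sigma_w$. Work on $[n]\times\mathbb Z_3\times\mathbb Z_2^2$. Let $A_w$ and $B_w$ act as $\sigma_w$ and shift $\mathbb Z_3$ by $1$ and $2$ respectively. Let $E_w=A_1$, except that it also flips the first bit where $\sigma_w$ has a fixed point. Flipping the second bit supplies every missing third vertex. Thus $\omega$ equals the supremum above plus a known constant. ∎

### 2. Rare tests

The input is a vector $\xi$ in a finite set carrying a positive law $P_0$ of mean zero. A *test* is a linear form $f$ with $|f(\xi)|\le1/10$. It outputs $\pm1$ with mean $f(\xi)$. We also allow the test $\mathsf R$ that outputs $\xi$.

Fix a small $\varepsilon$. A finitely supported measure $\mu$ on tests defines a channel. It applies $f$ with probability $\varepsilon\mu(f)$ and reports $f$ and the result. Otherwise it erases. Let $\mathcal I(\mu)$ be the mutual information between $\xi^n$ and its outputs.

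Let $\varphi(u)=\frac12\sum_\pm(1\pm u)\log(1\pm u)=u^2/2+u^4/12+\cdots$. For a signed measure $\mu$ on binary tests, put
$$\Psi_\mu(m)=\sum_f\mu(f)\,\varphi(f(m)).$$
One channel use carries information $\varepsilon(\mathbb E\Psi_\mu(\xi)-\Psi_\mu(\mathbb E\xi))$. Hence $\mu\succ\mu'$ whenever $\Psi_\mu-\Psi_{\mu'}$ is convex.

Adding $\rho\mathsf R$ to $\mu$ makes this relation strict, so that it survives rational approximation. We may therefore use computable real parameters and costs.

For times $t\ne t'$, let $m,m'$ be the means of $\xi_t,\xi_{t'}$ and let $C$ be their cross-covariance. Let $q_{tt'}(\mu,\mu')$ be the mutual information between a test at $t$ and a test at $t'$, integrated against $\mu\otimes\mu'$. Expanding $(1+z)\log(1+z)$ gives
$$q_{tt'}(\mu,\mu')=\sum_{l\ge2}\frac{(-1)^l}{l!\,(l-2)!}\big\langle\nabla^l\Psi_\mu(m),\,C^{\otimes l}\,\nabla^l\Psi_{\mu'}(m')\big\rangle.\tag{9}$$

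Mutual information is affine in the measure used at each single time. So $\partial_\mu\mathcal I$ is $\varepsilon$ times a sum of one-letter informations, and
$$\partial_\mu\partial_{\mu'}\mathcal I=-\varepsilon^2\sum_{t\ne t'}\mathbb E\,q_{tt'}(\mu,\mu').\tag{10}$$
Each term is evaluated under the posterior given the outputs at the remaining times. Define
$$V(\mu,\mu')=\sup_{n,\,p(\xi^n)}\frac1n\Big[-\sum_{t\ne t'}q_{tt'}(\mu,\mu')-\frac\rho{4\varepsilon}\sum_tD(P_{\xi_t}\|P_0)\Big]\ge0 .$$

**Lemma 5.** Suppose $s\succ\nu$. Then
$$\tfrac12\,\partial_\mu\partial_{\mu'}\mathcal I(\nu)+\tfrac12\Big[\mathcal I(s+\rho\mathsf R)-\mathcal I(s)+\varepsilon\rho\sum_t\mathbb E\log P_0(\xi_t)\Big]\le\frac{\varepsilon^2}2(1+O(\varepsilon))\,nV(\mu,\mu').$$
The bracket is nonpositive.

*Proof.* By (10), $\mathcal I$ is concave in positive directions. So $\mathcal I(s+\rho\mathsf R)-\mathcal I(s)$ is at most $\varepsilon\rho\sum_tH(\xi_t\,|\,s\text{-outputs at other times})$. These entropies increase when $s$ is replaced by $\nu$. The bracket is therefore at most $-\varepsilon\rho\sum_t\mathbb ED(P_{\xi_t}\|P_0)$, under the $\nu$-posteriors.

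Erasures are independent of the input and have probability $1-O(\varepsilon)$. Conditioning on the other times is the same as conditioning on all outputs when $t$ and $t'$ are erased. Both sums can thus be written over the erased times, under one posterior. Now apply the definition of $V$. ∎

Call a law *sparse* if all its marginals are $P_0$ and it has a dependency graph of bounded degree. Three connected times are all unerased with probability $O(\varepsilon^3)$. Hence, for a sparse law,
$$\mathcal I(\mu)=n\,I(P_0,\mu)-\frac{\varepsilon^2}2\sum_{t\ne t'}q_{tt'}(\mu,\mu)+O(\varepsilon^3n),\tag{11}$$
with a computable constant. Here $I(P_0,\mu)$ is the one-letter information.

### 3. Reduction to bounded degree

**Lemma 6.** Consider a sequence of laws of uniformly bounded vectors $(p_t,v_t)$. Put $X_{tt'}=\|\operatorname{Cov}(p_t,v_{t'})\|$. For a set $T$ of times put
$$\Gamma(T)=\sum_{t,t'\in T}\|\operatorname{Cov}(p_t,p_{t'})\|^2\,\|\operatorname{Cov}(v_t,v_{t'})\|^2.$$

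(a) $\sum_{t\in T}\sum_{t'}X_{tt'}^2X_{t't}^2\le\sqrt{\Gamma(T)\,\Gamma([n])}$.

(b) Suppose $\operatorname{Cov}(p_t,p_{t'})=\gamma\operatorname{Cov}(v_t,v_{t'})+E_{tt'}$ for $t\neq t'$, where $0\le\gamma\to0$. Suppose also that $\sum_{t\ne t'}(\|E_{tt'}\|^2+\gamma^2\|\operatorname{Cov}(v_t,v_{t'})\|^4)=o(n)$. Then for every $\eta>0$ there is a graph of degree $O_\eta(1)$ such that the pairs outside it contribute at most $\eta n+o(n)$ to $\sum_{t\ne t'}X_{tt'}^2X_{t't}^2$.

*Proof.* View the centered variables as vectors in $L^2$. Part (a) is the Cauchy–Schwarz inequality for sums over $t$ of the tensor $(\sum_ip_{ti}^{\otimes2})\otimes(\sum_jv_{tj}^{\otimes2})$ and its swap.

Under (b), $\Gamma(T)\lesssim|T|+o(n)$. The Gram matrix of all the $p_{ti}$ is at most $cI+N$, where $N=\gamma\operatorname{Gram}(v)+E_+$ and $E_+$ is the positive part of $E$. So the $p_{ti}$ are the images under a contraction of vectors $\sqrt c\,e_{ti}\oplus n_{ti}$. Here the $e_{ti}$ are orthonormal and the $n_{ti}$ have Gram matrix $N$.

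Apply the adjoint contraction to the $v$'s. This gives $X_{tt'}\le X^{(1)}_{tt'}+X^{(2)}_{tt'}$, where $\sum_t(X^{(1)}_{tt'})^2\lesssim1$ by Bessel's inequality. The argument of (a) gives $\sum(X^{(2)}_{tt'})^2X_{t't}^2=o(n)$.

Hence pairs with $\min(X_{tt'},X_{t't})\le h$ contribute $O(h^2n)+o(n)$. There are only $O(n/h^4)$ other pairs. Remove those that meet a time of high degree, using (a) to bound their contribution. ∎

We use this lemma when, in addition, $\sum_tD(P_{\xi_t}\|P_0)=o(n)$ and certain covariances have sum of squares or fourth powers $o(n)$. Then, for all but $o(n)$ times, throughout the ball of radius three in the graph, the marginals are $P_0+o(1)$ and those covariances are $o(1)$. We say that such statements hold *locally*. The number $\eta$ is sent to zero afterwards.

## Appendix D: Core II

### 1. The channels

Let $d$ be a signed measure with $\Psi_d$ convex, and let $\mu=|d|$. The three receivers are
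$$Y_1:\ \mu+d+\rho\mathsf R,\qquad Y_2:\ \mu-d,\qquad Y_3:\ \mu/\lambda .$$
The weight is $\beta=\lambda>1$ and the cost is $\frac12\varepsilon\rho\log P_0(\xi)$. Then $Y_1\succ Y_3$.

Concavity gives $\lambda\mathcal I(\mu/\lambda)\ge\mathcal I(\mu)$. Also,
$$\tfrac12\mathcal I(\mu+d)+\tfrac12\mathcal I(\mu-d)-\mathcal I(\mu)=\tfrac12\int_{-1}^1(1-|r|)\,\partial_d^2\mathcal I(\mu+rd)\,dr,$$
and $\mu+d\succ\mu+rd$ throughout. Lemma 5 therefore gives
$$\Theta\le\tfrac12\varepsilon^2(1+O(\varepsilon))\,V(d,d).$$
By (11), a sparse law attains
$$\Phi=\tfrac12\varepsilon^2\Big(-\sum_{t\ne t'}q_{tt'}(d,d)-O_d(\rho+\lambda-1+\varepsilon)\,n\Big).$$
It remains to choose $d$.

### 2. The polynomial

Fix a triangle system. Each triangle has three *edges* $e$, with permutations $\pi_e=g_{\tau,i+1}g_{\tau,i}^{-1}$. Each triangle defines a *walk* of length three along its edges, with a large weight. Each listed pair defines a walk of length two, with the weight of the pair: follow the first arrow, then the inverse of the second.

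The input consists of signs, called *labels* $u$ and *copies* $z$, and $P_0$ is uniform. Each edge has labels $u_e,\bar u_e$ and copies $z_e,\bar z_e$. Each walk of length $r$ has a label $y_0=y_r$ and copies $y_1,\dots,y_{r-1}$.

We form pairs of monomials $(A_j,B_j)$. For each edge, take
$$(u_e^pz_e^2,\ \ \bar u_e^2\bar z_e^p).$$
For each step of a walk along an edge $e$, take
$$(u_e^pz_e^2y^4,\ \ \bar u_e^2\bar z_e^p\bar y^4).$$
Here $y$ and $\bar y$ are the two consecutive walk variables, at the tail and head of $e$ respectively. The even exponents $p\ge8$ are chosen so that different pairs have different degrees. Put
$$\Psi=|u|^2+\delta\Big[|u|^2|z|^2+\kappa\sum_j\big(B_j-N\gamma_j\,\chi(u)A_j\big)\Big].$$

The coefficients $\gamma_j>0$ are fixed below, and $N$ is large. With $k$ labels, $\chi=(1-(|u|^2/k)^D)^{N'}$. Here $D$ exceeds the degrees of all $A_j,B_j$, and $N'$ is so large that $N\chi(u)|u|^6\le1$ on the cube.

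All $z$-derivatives of the sum over $j$ are then $O(|u|^2)$, uniformly in $N$. Fix $\kappa$ small, independently of $N$. Every monomial of $\Psi$ has degree at least two in the labels. For small $\delta$, it follows that
$$\nabla^2\Psi\succeq\tfrac12\big(I_u\oplus\delta|u|^2I_z\big).\tag{12}$$

Every even polynomial without a constant term is a limit of functions $\Psi_d$, uniformly on complex balls. To see this, write it as a combination of powers of linear forms, and take divided differences of $\varphi(\eta f)/\eta^2$ in $\eta^2$.

We approximate $\Psi+\zeta|\xi|^2$ in this way, for a tiny $\zeta>0$. For a close enough approximation, $\Psi_d$ is convex. The term $\zeta|\xi|^2$ adds at least $2\zeta^2\|C\|^2$ to (9), which absorbs the approximation error. On sparse laws it costs only $O(\zeta n)$. We may thus compute (9) with $\Psi$ itself.

### 3. A pointwise bound

Let $\alpha,\alpha'$ be the norms of the label means at $t,t'$. Let $P,X,X',W$ be the norms of the label–label, label–copy, copy–label and copy–copy blocks of $C$. By (12), the $l=2$ term of (9) is at least an absolute constant times
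$$P^2+\delta(\alpha^2X'^2+\alpha'^2X^2)+\delta^2\alpha^2\alpha'^2W^2.\tag{13}$$

Expand the terms with $l\ge3$ into monomials, each with a factor $\delta^2$. Each monomial contains at least two label factors from each time. They fall into three groups.

1. All covariance factors are of type $W$. These terms total $O(\kappa^2\delta^2\alpha^2\alpha'^2W^2)$, uniformly in $N$. They are absorbed by (13).
2. There is no factor of type $P$, and there are at least two each of types $X$ and $X'$. Denote the sum of these terms by $\delta^2q^0_{tt'}$.
3. Every other term is $O_N(\delta^2ab)$, with $a\in\{P,\alpha X',\alpha'X\}$ and $b\in\{P,\alpha X',\alpha'X,\alpha\alpha'W,XX'\}$.

To check the third claim, first suppose that a factor $P$ occurs. Take $a=P$, and form $b$ from one further label factor at each time, adding a factor $W$ if needed. If no factor $P$ occurs, the label factors give, up to symmetry, one of
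$$(\alpha X')^2,\qquad(\alpha X')(\alpha'X),\qquad(\alpha X')(XX'),\qquad(\alpha X')(\alpha\alpha'W).$$

By the arithmetic–geometric mean inequality, the third group is absorbed by (13) up to $O_N(\delta^3)X^2X'^2$. Therefore
$$q_{tt'}\ge cP^2+\delta^2q^0_{tt'}-O_N(\delta^3)X^2X'^2,\qquad |q^0_{tt'}|\lesssim_NX^2X'^2.\tag{14}$$

At zero means, only monomials of equal degree pair with each other. Two $A$'s cannot pair without a factor $P$, and neither can the higher terms of $\chi$ pair with anything. Up to $O(1/N)X^2X'^2$, the quantity $-q^0/(\kappa^2N)$ is therefore the sum of the pairings of $A_j$ with $B_j$.

Choose the $\gamma_j$ so that, in the sum over ordered pairs of times, each edge earns
$$\operatorname{Cov}(u_{e,t},\bar z_{e,t'})^p\,\operatorname{Cov}(z_{e,t},\bar u_{e,t'})^2.\tag{15}$$
For each step, choose $\gamma_j$ so that the corresponding product, times $\operatorname{Cov}(y_t,\bar y_{t'})^4$, has coefficient $\theta$ times the weight of the walk. A step also produces other matchings of its factors. Each of these is divisible by $\operatorname{Cov}(u_{e,t},\bar z_{e,t'})^2$.

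### 4. The value

Let $n_e$ be the number of edges. Let $w_0$ be the total weight of the pairs plus three times the total weight of the triangles. We claim that
$$\frac{V(d,d)}{\delta^2\kappa^2N}=n_e+\theta\big(w_0+\omega+o(1)\big).\tag{16}$$
The parameters are chosen in the order $\theta$, $1/N$, $\delta$, $\zeta$, the approximation, $(\rho,\lambda-1)$, $\varepsilon$. Each is sufficiently small given the previous ones.

*Lower bound.* Given a solution, take independent labels. Put $z_{e,t}=\bar u_{e,\pi_et}$ and $\bar z_{e,\pi_et}=u_{e,t}$. Copy each $y_0$ along its walk. The pointwise distinctness in a solution makes every marginal equal to $P_0$, so the law is sparse.

Every edge earns $1$. A walk of length $r$ earns $r-1$, plus one more when it closes. This gives the lower bound in (16), with computable errors.

*Upper bound.* Take a law that nearly attains $V$. Apply Lemma 6(a) with $p=u$ and $v=z$. It gives $\sum X^2X'^2\lesssim n+\sum P^2$. By (14), $\sum P^2=o(n)$ and $\sum_tD(P_{\xi_t}\|P_0)=o(n)$, even after multiplication by any constant depending on $N$.

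Lemma 6(b), with $\gamma=0$, reduces the sum to a graph of bounded degree on which the labels are locally orthonormal.

By Bessel's inequality, the sum of (15) over either time is at most $1+o(1)$. The steps earn $O(\theta)$ per time. So each edge earns $1-O(\theta)$ on average. For all but a fraction of the times that vanishes with $\theta$, there is then a unique partner at which both covariances in (15) are close to $\pm1$. These partners define partial permutations $\pi_e$.

Off these matched pairs, the step terms are negligible because of their factor $\operatorname{Cov}(u_{e,t},\bar z_{e,t'})^2$. On a matched pair, the independence of the coordinates under $P_0$ leaves only $\operatorname{Cov}(y_t,\bar y_{t'})^4$.

Consider a walk that does not close. Its two end labels are orthogonal. If its length is two, it earns at most $1$, by Bessel's inequality. If its length is three, one of its angles is at least $30^\circ$, so it earns at most $2+9/16$.

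With a large enough computable triangle weight, open triangles do not pay, since partial solutions can be completed. This proves (16). With Lemma 4 it proves Theorem 2 for Core II. ∎

## Appendix E: Core III

### 1. An identity for two common receivers

Let the private receivers be $s_\pm+\rho\mathsf R$ and the common receivers $c_3,c_4$, with $s_\pm\succ c_3,c_4$. Put $\mu_0=\frac12(s_++s_-)-\beta(c_3+c_4)$ with $\beta>1$, and suppose $\Psi_{\mu_0}\ge0$. Use the cost $\varepsilon\rho\log P_0(\xi)-\varepsilon\Psi_{\mu_0}(\xi)$.

Define the linear functional
$$\mathcal A(\mu)=\int_0^1\partial_\mu\mathcal I\big(rc_3+(1-r)c_4\big)\,dr.$$
Then $\mathcal I(c_3)-\mathcal A(c_3)=\mathcal I(c_4)-\mathcal A(c_4)$. Call this number $\Delta$. It is nonnegative, since removing the $c_4$-tests from the conditioning turns $\mathcal A(c_3)$ into $\mathcal I(c_3)$.

Integrating over the triangle with vertices $c_3,c_4,s$ gives
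$$\mathcal I(s)=\Delta+\mathcal A(s)+\iint_{0\le r'\le r\le1}\partial_{s-c_3}\partial_{s-c_4}\mathcal I\big((1-r)c_4+(r-r')s+r'c_3\big)\,dr'\,dr .$$
In (2), $\Delta$ has coefficient $1-2\beta<0$. Also $\mathcal A(\mu_0)\le\varepsilon\sum_t\mathbb E\Psi_{\mu_0}(\xi_t)$. Every channel in the triangle is more noisy than $s$. Lemma 5 therefore gives
$$\Theta\le\tfrac12\varepsilon^2(1+O(\varepsilon))\max_\pm V(s_\pm-c_3,\ s_\pm-c_4).\tag{17}$$

### 2. The channels

Fix a triangle system, with one *slot* for each vertex of each triangle. Choose rational weights $w_i\in(0.3,0.36)$ that sum to one on each triangle, so that no other multiset of weights sums to one. A generic choice works.

The input is $(x,y)$, with one coordinate of each per slot. Under $P_0$ the coordinates are independent. Each $x_i$ is a uniform sign. Each $y_i$ equals $1-1/w_i$ with probability $w_i$, and $1$ otherwise.

Suppose a listed pair of weight $a$ has arrows from slot $g$ to slot $h$ and from slot $g'$ to slot $h'$. Put
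$$F(x)=\sum_iw_ix_i^4+\theta\sum_{\text{pairs}}\big(3a\,x_g^2x_{g'}^2+x_h^2x_{h'}^2\big)+\theta^3|x|^4 .$$
For small $\theta$, this is a positive combination of fourth powers of linear forms. Moreover $\nabla^2F(x)\succeq c|x|^2I$ for some $c=c(\theta)>0$.

With $\sigma=\beta^{-1/2}$, put
$$F_\pm=\tfrac\beta2\Big[F\big(x\mp(1+\sigma)y\big)+F\big(x\mp(1-\sigma)y\big)\Big],\qquad F_3=(1-1/\beta)F(x).$$
We choose positive measures such that
$$\Psi_{s_\pm}=\beta|x|^2+\beta|y|^2\pm2\sqrt{\beta^2-\beta}\;x^{\mathsf T}y+\delta F_\pm,\qquad\Psi_{c_3}=|x|^2+\delta F_3,\qquad\Psi_{c_4}=|y|^2,$$
up to even remainders of size $O(\delta^{3/2})$ that vanish to fourth order at zero.

To do so, realize each fourth power by a test scaled by $\delta^{1/4}$. These tests have quadratic part $O(\sqrt\delta)$. Supply the rest of the quadratic part with tests scaled by $\delta$. The parameters are chosen in the order $\theta,1/\beta,\delta,\rho,\varepsilon$.

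The quadratic part of $\Psi_{\mu_0}$ vanishes. Its quartic part is at least $\delta(F(x)+\beta F(y))$. Hence $\Psi_{\mu_0}\ge0$ for small $\delta$.

From now on we treat $s_+$. The case of $s_-$ follows by replacing $y$ with $-y$, since only means and variances under $P_0$ are used. Put $p=x+y$ and $v=x-y$. The quadratic parts of $\Psi_{s_+}-\Psi_{c_3}$ and $\Psi_{s_+}-\Psi_{c_4}$ are $|\ell_3|^2$ and $|\ell_4|^2$, where
$$\ell_3=\sqrt{\beta-1}\,x+\sqrt\beta\,y,\qquad\ell_4=\sqrt\beta\,x+\sqrt{\beta-1}\,y.$$

The null directions of $\ell_3$ are $(h,-\sqrt{1-1/\beta}\,h)$. For large $\beta$, each fourth power $f^4$ in $F$ contributes to the second derivative of $F_+-F_3$ in such a direction at least
$$12f(h)^2\big[3\beta f(v)^2+3f(y)^2-f(x)^2\big]\ge12f(h)^2\big[f(v)^2+f(y)^2\big].$$
The same estimate holds for $F_+$ along the null directions of $\ell_4$. So, for $j=3,4$ and small $\delta$,
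$$\nabla^2(\Psi_{s_+}-\Psi_{c_j})(m)[\eta,\eta]\gtrsim|\ell_j(\eta)|^2+\delta|m|^2|\eta|^2.\tag{18}$$
In particular, all four less noisy relations hold.

### 3. Lower bound

For quartic forms, define $[\cdot,\cdot]_{tt'}$ bilinearly by $[f^4,f'^4]_{tt'}=\operatorname{Cov}(f(\xi_t),f'(\xi_{t'}))^4$.

Take a solution. For each triangle $\tau$ and each $k\in[n]$, consider its three slots at the times $g_{\tau,i}(k)$. Give them one common random sign $x$. Independently draw one of the three slots with probabilities $w_i$, and give it the value $y_i=1-1/w_i$. Give the other two the value $1$.

This law is sparse. For $t\ne t'$ it satisfies $\operatorname{Cov}(x_t,x_{t'})=-\operatorname{Cov}(y_t,y_{t'})$, and the mixed covariances vanish.

Apply (11) and (9) to (2). The first-order terms cancel against the cost. The $l=2$ terms cancel, because $2\beta^2-2(\beta^2-\beta)=2\beta$. The $l=3$ terms vanish at zero mean. For $l=4$, with $r,r'$ independent and uniform on $\{1\pm\sigma\}$,
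$$[F_\pm,F_\pm]=\beta^2\,\mathbb E(1-rr')^4\,[F(x),F(x)]=O(1)\,[F(x),F(x)].$$
The common receiver $c_3$ contributes $\beta[F_3,F_3]$ with the opposite sign. Hence
$$\frac{\Phi}{6\varepsilon^2\delta^2\beta n}=\frac1n\sum_{t\ne t'}[F(x),F(x)]_{tt'}+o(1)=\sum_iw_i(1-w_i)+\theta^2\cdot\text{value}+O(\theta^3)+o(1),\tag{19}$$
with computable errors. Here $o(1)$ is taken at fixed $\theta$.

### 4. Upper bound

Write $C_{pp},C_{pv},C_{vp},C_{vv}$ for the blocks of $C$. Let $C^+$ consist of the two cross-covariances between $\ell_3$ and $\ell_4$. Up to constants depending on $\beta$, its norm is that of the pair
$$\big(C_{pp}-\gamma C_{vv},\ \ C_{pv}-C_{vp}\big),\qquad\text{where }0<\gamma=O(\beta^{-2}).$$

Add (9) for the two orders of $t,t'$, with $\mu=s_+-c_3$ and $\mu'=s_+-c_4$.

- By (18), the $l=2$ terms are at least $c\|C^+\|^2+c\delta(|m|^2+|m'|^2)\|C\|^2$.
- The $l=3$ terms are $O(\delta^2|m||m'|\|C\|^3)$, and are absorbed by the $l=2$ terms.
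- The terms with $l\ge4$ are $12\delta^2[F_+-F_3,F_+]+O(\delta^{5/2})\|C\|^4$ for each order.

Now $F_+=\beta F(v)+\frac12\nabla^2F(v)[y,y]+F(y)/\beta$. Also $[F(v),F(v)]\gtrsim\|C_{vv}\|^4$. The cross terms between $F(v)$ and the middle term are $O(\|C_{vv}\|^2\|C\|^2)$. Summed over the two orders, we therefore have
$$-\frac{q_{tt'}}{12\delta^2\beta}\le[F(x),F(v)]_{tt'}-c\beta\|C_{vv}\|^4-\Lambda\|C^+\|^2+O(1/\beta)\|C\|^4.\tag{20}$$
Here $c$ does not depend on $\beta$, and $\Lambda\to\infty$ as $\delta\to0$.

Cauchy–Schwarz for fourth tensor powers bounds $\sum\|C_{pv}\|^4$ in terms of $\sum\|C_{pp}\|^4$ and $\sum\|C_{vv}\|^4$, with the diagonal included. Hence
$$\sum_{t\ne t'}\|C\|^4\lesssim n+\sum_{t\ne t'}\big(\|C_{vv}\|^4+\|C_{pp}-\gamma C_{vv}\|^2\big).$$

Take a law that nearly attains $V$. By (20), $\sum\|C\|^4=O(n)$. The sums of $\|C_{vv}\|^4$, $\|C_{pp}-\gamma C_{vv}\|^2$, $\|C_{pv}-C_{vp}\|^2$ and $D(P_{\xi_t}\|P_0)$ are all $o(n)$.

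Lemma 6(b) now reduces the sum to a graph of bounded degree. Locally on this graph, the $p_{ti}$ are orthogonal, and
$$H_{tt'}:=\operatorname{Cov}(x_t,x_{t'})=\operatorname{Cov}(x_t,v_{t'})=\tfrac12\operatorname{Cov}(v_t,p_{t'}).$$
It remains to bound $\sum[F(x),F(x)]_{tt'}$ on the graph.

Under $P_0$ we have $\operatorname{Var}p_i=\operatorname{Var}v_i=1/w_i$ and $\operatorname{Cov}(v_i,p_i)=2-1/w_i$. Bessel's inequality for $v_{ti}$ therefore gives, locally,
$$\sum_{t',j}w_j\,H_{ti,t'j}^2\le1-w_i .$$
The part of the sum of order $\theta^0$ equals $\sum_{t,i}w_i(1-w_i-d_{ti})$, where
$$d_{ti}=\Big(1-w_i-\sum_{t',j}w_jH_{ti,t'j}^2\Big)+\sum_{t',j}w_jH_{ti,t'j}^2\big(1-H_{ti,t'j}^2\big)\ge0 .$$

The part of order $\theta$ consists of terms $H_{ti,t'h}^2H_{ti,t'h'}^2$ with $h\ne h'$. Since $x_{t'h}$ and $x_{t'h'}$ are orthonormal, $H_{ti,t'h'}^2\le1-H_{ti,t'h}^2$. So this part is $O(\theta)\sum d_{ti}$, and it is absorbed by the deficit. The rest is $O(\theta^2n)$. Comparison with (19) gives $\sum d_{ti}=O(\theta^2n)$.

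Consider any slot $(t,i)$ outside a fraction that vanishes with $\theta$. Its entries $H_{ti,t'j}$ are close to $0$ or $\pm1$, and those close to $0$ have a small sum of squares. The weights of the entries close to $\pm1$ sum to nearly $1-w_i$. By the choice of the weights, these entries belong to exactly the other two slots of the same triangle.

Near-equality of signs is transitive, and distinct slots at the same time are independent. The entries close to $\pm1$ thus form a partial solution of the triangle system. The part of order $\theta^2$ is its value, up to an error that vanishes with $\theta$. Hence
$$\frac{V}{12\delta^2\beta}\le\sum_iw_i(1-w_i)+\theta^2\big(\omega+o(1)\big).$$
Together with (17), (19) and Lemma 4, this proves Theorem 2 for Core III. ∎
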